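\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem*{Rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\Tt}{\widetilde{T}}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\It}{\widetilde{I}}
\newcommand{\alphac}{\check{\alpha}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\re}{\operatorname{Re}}
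\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}

\title[Eisenstein series for wild covers]{Pseudo-spherical Eisenstein series for wild covers and a global Shimura correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gt$ be the $n$-fold cover of a split, almost simple, simply connected group over a number field containing the $n$-th roots of unity. At places dividing $n$ there are in general no spherical vectors. We replace the trivial representation of a maximal compact subgroup by one built through parahoric induction, following Karasiewicz and Takeda, and determine the unramified Eisenstein spectrum of $\Gt$ for every Cartan type and every $n$. We prove:

1) The Eisenstein spectrum attached to a distinguished character of the covering torus is isometric to the corresponding spectrum of an explicit linear group. This holds for the pseudo-spherical $K$-type, and for a family of $K$-types that covers all levels at the finite places.

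2) The pseudo-spherical residual representations in this spectrum have multiplicity one and are indexed by the distinguished nilpotent orbits of the metaplectic dual Lie algebra. This is the analogue of Arthur's prediction for linear groups.

3) Over every local field of characteristic zero, including $\R$ and $\C$, the pseudo-spherical representations with unipotent parameters are unitary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations and objectives}
Consider the spherical automorphic forms on a split semisimple group that come from Eisenstein series induced from the trivial character of a Borel subgroup. Arthur's conjectures \cite{Ar} predict that the square-integrable ones are indexed by the distinguished nilpotent orbits of the dual Lie algebra. The regular orbit gives the constant function. The prediction was studied for $G_2$ by Langlands \cite{La}, for classical groups by M\oe glin \cite{Moe}, and for exceptional groups by Kim \cite{Kim} and Miller \cite{Mi}. It is now a theorem of De Martino--Heiermann--Opdam \cite{DHO1,DHO2} and Kazhdan--Okounkov \cite{KO}.

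The spectral theory of Eisenstein series is also available for covering groups \cite{MW}, and covering groups have dual groups \cite{Mc,We2,GG}. So the same prediction can be made for them, with the theta representation in the role of the constant function. Our objective is to prove it.

Over a number field the obstacle lies at the places dividing the degree of the cover, where the cover is \emph{wild}. There it need not split over a maximal compact subgroup. The Gindikin--Karpelevich formula at the remaining places yields only incomplete zeta functions. This is not enough, because square-integrability of a residue depends on cancellations in the constant term, and every local factor takes part in them.

\subsection{Earlier work}
Theta representations were constructed by Kazhdan--Patterson \cite{KP} for covers of $\mathrm{GL}_r$, and by Loke--Savin \cite{LS} for double covers of Chevalley groups over $\mathbb{Q}$. Gao \cite{Gao} computed the constant terms of Eisenstein series on general covers outside a finite set of places, and treated residual spectra in low rank. Much more is known in two families: covers of $\mathrm{GL}_r$, by Flicker--Kazhdan \cite{FK}, and the double cover of $\mathrm{Sp}_{2r}$, by Gan--Ichino \cite{GI} and Li \cite{Li}. Beyond these, we know of no determination of the unramified residual spectrum of a cover in higher rank.

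Our starting point is an idea of Karasiewicz and Takeda \cite{KT}. They apply Dat's parahoric induction \cite{Dat,CMO} to a Weyl-invariant representation of the compact covering torus. For double covers of simply-laced groups of rank at least $2$, they show that the result extends to a hyperspecial subgroup and behaves like the trivial representation. They expect the same for all covers. Their paper is local and does not consider the automorphic spectrum.

\subsection{Main results}
Let $G$ be split, almost simple and simply connected over a number field $F$ that contains the $n$-th roots of unity. Let $\Gt(\A)$ be the $n$-fold cover of $G(\A)$. Let $G'$ be the split group whose coroots are the modified coroots $n_\alpha\alphac$ of the cover (\S\ref{SS:covers}), and let $\mathfrak g^\vee$ be its dual Lie algebra.

Fix a distinguished automorphic character $\omega$ of the center of the covering torus. Such characters exist (Proposition \ref{P:omega}). It determines principal series $I(\lambda)=\bigotimes_v I_v(\lambda)$ and a space $L^2_\omega\subseteq L^2(G(F)\backslash\Gt(\A))$ spanned by their Eisenstein series. Let $L^2_1(G')$ be the corresponding space for the trivial character on $G'$.

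The local input is a Gindikin--Karpelevich formula valid at every place.

\begin{Thm}[Theorems \ref{T:extension} and \ref{T:GK}]\label{T:introA}
At each place $v$ there are a maximal compact subgroup $K_v$ and an irreducible genuine representation $\sigma_v$ of $\Kt_v$ that occurs once in every $I_v(\lambda)$. The intertwining operator of a simple root $\alpha$ acts on it by
\[
|n_\alpha|_v^{1/2}\,\frac{\zeta_v(s)}{\zeta_v(s+1)},\qquad s=\la\lambda,n_\alpha\alphac\ra .
\]
\end{Thm}

We call $\sigma=\bigotimes_v\sigma_v$ the \emph{pseudo-spherical} $K$-type. For each finite $v$, choose a simple module $E_v$ of the finite Hecke algebra of the Weyl group, equal to the index character $\one$ for almost all $v$. The family $E=(E_v)$ defines a representation $\rho_E$ of $K=\prod K_v$. It also defines a representation $\rho'_E$ of the standard maximal compact subgroup $K'$ of $G'(\A)$.

\begin{Thm}[Theorem \ref{T:global}, Proposition \ref{P:exhaust}]\label{T:introB}
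For every $E$ there is a unitary isomorphism
\[
\Hom_{\Kt}(\sigma\otimes\rho_E,\,L^2_\omega)\;\cong\;\Hom_{K'}(\rho'_E,\,L^2_1(G'))
\]
that preserves the spectral parameter $\lambda$. Every irreducible subrepresentation of $L^2_\omega$ that contains $\sigma_v$ at the archimedean places contributes to the left side for some $E$.
\end{Thm}

For a nilpotent element $e\in\mathfrak g^\vee$, let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $h$ dominant, and put $\lambda_e=h/2$. Let $J_v(\lambda)$ be the irreducible subquotient of $I_v(\lambda)$ that contains $\sigma_v$. Combining Theorem \ref{T:introB} with the linear theorem gives our main result.

\begin{Thm}[Theorem \ref{T:discrete}]\label{T:introC}
The irreducible subrepresentations of $L^2_\omega$ that contain $\sigma$ are exactly the representations $\bigotimes_vJ_v(\lambda_e)$, where $e$ runs over the distinguished nilpotent orbits of $\mathfrak g^\vee$. Each occurs once in $L^2_\omega$.
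\end{Thm}

For example, for every $n$ the $n$-fold cover of $E_8$ has exactly eleven such representations. One of them is the theta representation.

\begin{Thm}[Theorem \ref{T:unitary}]\label{T:introD}
Over any local field of characteristic zero containing the $n$-th roots of unity, and for any distinguished character, $J(\lambda_e)$ is unitary for every nilpotent $e\in\mathfrak g^\vee$.
\end{Thm}

Over $\R$, Adams--Barbasch--Paul--Trapa--Vogan \cite{ABPTV} compare pseudo-spherical complementary series of the double cover with spherical ones of a linear group. Their method carries unitarity from the cover to the linear group. Theorem \ref{T:introD} goes in the other direction, at the unipotent parameters and in all types. Over $\C$ it gives, for each $n$, a family of spherical unitary representations of $G(\C)$ itself.

We comment on the proof. Two ideas come from \cite{KT}: constructing $\sigma_v$ by parahoric induction, and tensoring it with representations of the finite reductive quotient. We need the extension of $\sigma_v$ to $\Kt_v$ for all $n$ and all types, so we prove it here. The new tool is the average
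\[
\Gcal_\alpha=\int_{\Ocal^\times}w_\alpha(b)\,db
\]
of the Steinberg lifts of a reflection. These averages commute with the compact torus and satisfy the braid relations exactly, although the cover does not split. We choose the extension so that, on vectors fixed by the positive root groups, $\Gcal_\alpha$ equals the average over $x_{-\alpha}(\Ocal)$. This identity reduces the intertwining integral to a geometric series.

Globally, the factors $|n_\alpha|_v^{1/2}$ cancel by the product formula. What remains is a constant of modulus one, and positivity of the $L^2$ inner product forces it to be $1$.

We do not reprove the theorem for linear groups; it is quoted as Theorem \ref{T:linear} and used only in \S\ref{S:discrete}. We say nothing about cusp forms, other cuspidal supports, or other archimedean $K$-types.

In \S\ref{S:prelim} we collect background. In \S\ref{S:torus} and \S\ref{S:K} we construct $\sigma_v$, and in \S\ref{S:GK} we compute the intertwining operators. The global correspondence is proved in \S\ref{S:global}, and its consequences in \S\ref{S:discrete}.

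\medskip
\begin{center}{\bf Notation and assumptions}\end{center}

In \S\S\ref{S:prelim}--\ref{S:GK}, $F$ is a local field of characteristic zero with normalized absolute value. When it is non-archimedean, $\Ocal$, $\p$, $\varpi$ and $q$ have their usual meanings. In \S\S\ref{S:global}--\ref{S:discrete}, $F$ is a number field.

We identify $\mu_n\subseteq F^\times$ with a subgroup of $\C^\times$. A representation of a cover is \emph{genuine} if $\mu_n$ acts through this identification. A tilde denotes the preimage in the cover.

Integrals over compact groups use the Haar measure of mass one, and $e_H$ is the average over a compact group $H$. Smooth representations of compact groups are given invariant inner products.

\section{Preliminaries}\label{S:prelim}

\subsection{Hilbert symbols}
Let $F$ be non-archimedean and let $m\mid n$. Let $c$ be the $m$-th Hilbert symbol, raised to a power prime to $m$. It is a perfect antisymmetric pairing on $F^\times/F^{\times m}$ \cite[Ch.~V, \S3]{Neu}. Its integral radical is
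\[
R_m=\{z\in\Ocal^\times : c(z,\Ocal^\times)=1\}.
\]

\begin{Lem}\label{L:Hilbert}\hfill
\begin{enumerate}
\item The annihilator of $\Ocal^\times$ in $F^\times$ is $R_mF^{\times m}$.
\item The map $k\mapsto c(\,\cdot\,,\varpi^k)$ identifies $\Z/m\Z$ with the character group of $R_m/\Ocal^{\times m}$.
\item $[\Ocal^\times:R_m]=|m|^{-1}$ and $\Ocal^\times=R_m(1+\p)$.
\end{enumerate}
\end{Lem}

\begin{proof}
An element $a$ annihilates $\Ocal^\times$ if and only if $F(a^{1/m})$ is unramified, and then $m$ divides its valuation. This gives (1). By perfectness, $R_m/\Ocal^{\times m}$ is dual to $F^\times/\Ocal^\times F^{\times m}$, which gives (2).

The index in (3) follows from $[\Ocal^\times:\Ocal^{\times m}]=m|m|^{-1}$. Finally, a root of unity of order prime to $q$ has an $m$-th root that is again such a root of unity, so it lies in $R_m$.
\end{proof}

\subsection{Covers of Chevalley groups}\label{SS:covers}
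Fix a pinning of $G$, with torus $T$, Borel subgroup $B=TU$, simple roots $\Delta$ and Weyl group $W$. Let $X$ and $Y$ be the character and cocharacter lattices. Let $Q$ be the $W$-invariant quadratic form on $Y$ with value $1$ on short coroots, and let $B_Q$ be its bilinear form. Put
\[
n_\alpha=\frac{n}{\gcd(n,Q(\alphac))},\qquad Y_{Q,n}=\{y\in Y: B_Q(y,Y)\subseteq n\Z\}.
\]
The group $G'$ is the split group with cocharacter lattice $Y_{Q,n}$, coroots $n_\alpha\alphac$ and roots $\alpha/n_\alpha$ \cite{Mc,We2}. Its Weyl group is $W$, with the same simple reflections $s_\alpha$. The space $X\otimes\C$ is a Cartan subalgebra of $\mathfrak g^\vee$.

Let $\Gt$ be the $n$-fold cover of Steinberg and Matsumoto \cite{St,Mat}. It splits canonically over unipotent subgroups. We write $x_\alpha(u)\in\Gt$ for the lifted root elements and put
\[
w_\alpha(a)=x_\alpha(a)x_{-\alpha}(-a^{-1})x_\alpha(a),\qquad h_\alpha(a)=w_\alpha(a)w_\alpha(-1).
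\]
Let $c_\alpha(a,b)=(a,b)_n^{Q(\alphac)}$. It is a perfect pairing on $F^\times/F^{\times n_\alpha}$. For $t\in\Tt$ we have the standard relations
\begin{gather}
t\,x_\alpha(u)\,t^{-1}=x_\alpha(\alpha(t)u),\qquad t\,w_\alpha(a)\,t^{-1}=w_\alpha(\alpha(t)a),\label{E:torus}\\
w_\alpha(a)\,x_\beta(u)\,w_\alpha(a)^{-1}=x_{s_\alpha\beta}(\pm a^{-\la\beta,\alphac\ra}u),\quad\text{and likewise for }w_\beta(u),\label{E:weyl}\\
w_\alpha(a)^{-1}=w_\alpha(-a),\qquad w_\alpha(a)=w_{-\alpha}(-a^{-1}),\label{E:inverse}\\
w_\alpha(ab)=c_\alpha(a,b)^{-1}h_\alpha(a)\,w_\alpha(b).\label{E:cocycle}
\end{gather}
Lifts of $y(a)$ and $y'(b)$ have commutator $(a,b)_n^{B_Q(y,y')}$. In particular $[h_\alpha(a),t]=c_\alpha(a,\alpha(t))$.

We will use two identities in rank one. For $u,v\ne0$ and $z=1+uv\neq0$,
\begin{gather}
x_{-\alpha}(v)=x_\alpha(v^{-1})\,w_\alpha(-v^{-1})\,x_\alpha(v^{-1}),\label{E:bruhat}\\
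x_\alpha(u)x_{-\alpha}(v)=x_{-\alpha}(v/z)\cdot w_\alpha(u)w_\alpha(u/z)^{-1}\cdot x_\alpha(u/z).\label{E:swap}
\end{gather}
The first restates the definition of $w_\alpha$. For the second, write $x_\alpha(u)=x_{-\alpha}(u^{-1})w_\alpha(u)x_{-\alpha}(u^{-1})$ using \eqref{E:inverse}, and apply \eqref{E:bruhat} to $x_{-\alpha}(z/u)$.

Choose bases $(y_i)$ and $(y_i')$ of $Y$ with $B_Q(y_i,y'_j)=d_i\delta_{ij}$, and put $m_i=n/\gcd(n,d_i)$. Then
\begin{equation}\label{E:smith}
\Big[\prod_iy_i(a_i),\ \prod_iy'_i(b_i)\Big]=\prod_i(a_i,b_i)_n^{d_i}.
\end{equation}
So the center $Z$ of $\Tt$ is defined by the conditions $a_i\in F^{\times m_i}$.

\subsection{Parahoric induction}
Let $F$ be non-archimedean. The pinning determines a hyperspecial subgroup $K$, its first congruence subgroup $K_1$, and an Iwahori subgroup $I$. Put
\[
T_0=T\cap K,\qquad U_0=U\cap K,\qquad U_1=U\cap K_1,\qquad U_1^-=U^-\cap K_1 .
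\]
Then $\It=U_1^-\Tt_0U_0$ is an Iwahori decomposition. We write $P=e_{U_0}$ and $\bar P_1=e_{U_1^-}$. The following is \cite[Theorem 2.23]{CMO}, which builds on \cite[\S2]{Dat}.

\begin{Prop}\label{P:Dat}
For every irreducible representation $\tau$ of $\Tt_0$ there is a unique irreducible representation $i(\tau)$ of $\It$ with $i(\tau)^{U_0}\cong\tau\cong i(\tau)^{U_1^-}$. The operators $\bar P_1$ and $P$ give isomorphisms between these two subspaces, in the two directions. On any irreducible representation of $\It$ not of this form, $P\bar P_1=0$.
\end{Prop}

\section{Pseudo-spherical representations of $\Tt_0$}\label{S:torus}

\subsection{Distinguished characters}
The following notion is due to Savin \cite{Sa} and Gan--Gao \cite{GG}.

\begin{Def}
A genuine character $\omega$ of $Z$ is \emph{distinguished} if $\omega(h_\alpha(a))=1$ for all $\alpha\in\Delta$ and all $a\in F^{\times n_\alpha}$.
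\end{Def}

Fix such an $\omega$. Let $\pi$ be the irreducible representation of $\Tt$ with central character $\omega$. It is unitary and finite dimensional.

If $z\in Z$, then $\alpha(z)\in F^{\times n_\alpha}$. By \eqref{E:torus},
\begin{equation}\label{E:invariant}
w_\alpha(1)\,z\,w_\alpha(1)^{-1}=h_\alpha(\alpha(z))^{-1}z .
\end{equation}
Hence $\omega$ and $\pi$ are invariant under $W$.

Until \S\ref{SS:arch}, $F$ is non-archimedean.

\begin{Lem}\label{L:multfree}
The restriction of $\pi$ to $\Tt_0$ is multiplicity free.
\end{Lem}

\begin{proof}
The operators $\pi(t)$, for $t$ in a set of representatives of $\Tt/Z$, form a basis of $\operatorname{End}(\pi)$. They are eigenvectors for conjugation by $\Tt$. So the commutant of $\Tt_0$ is spanned by $\pi(C)$, where $C$ is the centralizer of $\Tt_0$ in $\Tt$. By \eqref{E:smith} and Lemma \ref{L:Hilbert}(1), $C\subseteq Z\Tt_0$. Thus $C$ is abelian.
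\end{proof}

\subsection{Choice of the hyperspecial subgroup}\label{SS:pinning}
Fix an irreducible constituent $\tau$ of $\pi|_{\Tt_0}$. Let $\alpha\in\Delta$ and $m=n_\alpha$. On $R_m$, the map $h_\alpha$ is a homomorphism into the center of $\Tt_0$. It acts on $\tau$ by a character trivial on $\Ocal^{\times m}$. By Lemma \ref{L:Hilbert}(2), this character is $c_\alpha(\,\cdot\,,a_\alpha)$ for some power $a_\alpha$ of $\varpi$.

We now replace $x_\alpha(u)$ by $x_\alpha(a_\alpha u)$ for each $\alpha\in\Delta$. This gives another pinning. By \eqref{E:cocycle}, the new $h_\alpha(z)$ is $c_\alpha(z,a_\alpha)^{-1}$ times the old one. So the relations of \S\ref{SS:covers} still hold, $\omega$ is still distinguished, and
\begin{equation}\label{E:normal}
\tau(h_\alpha(z))=1\qquad(\alpha\in\Delta,\ z\in R_{n_\alpha}).
\end{equation}
Through the end of \S\ref{S:GK} we use this pinning, and the groups $K$ and $I$ that it defines.

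\subsection{Averaged Weyl elements}
Let $V$ be a smooth genuine representation of $\Kt$, and let $V^\tau$ be its $\tau$-isotypic subspace under $\Tt_0$. For any root $\beta$ put
\[
\Gcal_\beta=\int_{\Ocal^\times}w_\beta(b)\,db .
\]

\begin{Lem}\label{L:average}
Let $\alpha\in\Delta$ and $m=n_\alpha$.
\begin{enumerate}
\item Let each of $A$ and $A'$ be either $\Ocal^\times$ or $1+\p$. Then the operator $\int_A\int_{A'}w_\alpha(zb)w_\alpha(b)^{-1}\,db\,dz$ acts on $V^\tau$ by the scalar $|m|$.
\item If $m\nmid k$, then $\int_{\Ocal^\times}c_\alpha(\varpi^k,b)^{-1}w_\alpha(b)\,db$ kills $V^\tau$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The integrand is $c_\alpha(z,b)^{-1}h_\alpha(z)$. By Lemma \ref{L:Hilbert}(3), its integral over $b$ is $h_\alpha(z)$ if $z\in R_m$, and $0$ otherwise. By the same lemma $[A:A\cap R_m]=|m|^{-1}$. Now apply \eqref{E:normal}.

(2) For $z\in R_m$ and $b\in\Ocal^\times$, relations \eqref{E:inverse} and \eqref{E:cocycle} give $w_\alpha(zb)=w_\alpha(b)h_\alpha(z^{-1})$. So for $\xi\in V^\tau$ the function $b\mapsto w_\alpha(b)\xi$ is invariant under $R_m$. The character $c_\alpha(\varpi^k,\,\cdot\,)$ is nontrivial on $R_m$.
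\end{proof}

\begin{Lem}\label{L:G}
The operators $\Gcal_\alpha$, for $\alpha\in\Delta$, are self-adjoint, commute with $\Tt_0$, and satisfy the braid relations of $W$. On $V^\tau$ we have $\Gcal_\alpha^2=|n_\alpha|$.
\end{Lem}

\begin{proof}
The first two claims follow from \eqref{E:inverse} and \eqref{E:torus}. The last follows from Lemma \ref{L:average}(1), applied to $\Gcal_\alpha\Gcal_\alpha^*$.

By \eqref{E:weyl}, $\Gcal_\alpha\Gcal_\beta=\Gcal_{s_\alpha\beta}\Gcal_\alpha$. Let $\alpha_1,\alpha_2,\dots,\alpha_k$ alternate between two simple roots, where $k$ is the order of $s_{\alpha_1}s_{\alpha_2}$. Then $s_{\alpha_1}\cdots s_{\alpha_{k-1}}\alpha_k=\alpha_2$. Moving the last factor to the left gives
\[
\Gcal_{\alpha_1}\cdots\Gcal_{\alpha_k}=\Gcal_{\alpha_2}\Gcal_{\alpha_1}\cdots\Gcal_{\alpha_{k-1}} . \qedhere
\]
\end{proof}

\section{Pseudo-spherical representations of $\Kt$}\label{S:K}

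Let $\sigma=i(\tau)$. In this section we extend $\sigma$ from $\It$ to $\Kt$.

For $V$ as above, let $V^\circ$ be the space of $U_0$-invariants in the $\sigma$-isotypic part of $V|_{\It}$. By Proposition \ref{P:Dat},
\begin{equation}\label{E:Vcirc}
V^\circ=P\bar P_1P\,V^\tau .
\end{equation}
When a simple root $\alpha$ is fixed, we put $m=n_\alpha$, $x=x_\alpha$, $\bar x=x_{-\alpha}$, and
\[
p_j=e_{x(\p^j)},\qquad \bar p_j=e_{\bar x(\p^j)}\qquad(j=0,1).
\]
Let $N_0\subseteq U_0$ and $N_1^-\subseteq U_1^-$ be generated by the root subgroups other than those of $\pm\alpha$. Both are normalized by $\Tt_0$, $x(\Ocal)$ and $\bar x(\Ocal)$. We have $P=e_{N_0}p_0$ and $\bar P_1=e_{N_1^-}\bar p_1$.

\subsection{A constant in rank one}
The use of \eqref{E:swap} in the next proof follows \cite{KT}.

\begin{Lem}\label{L:constant}
If $\xi\in V^\circ$, then $p_0\bar p_1\xi=P\bar p_1\xi=|m|\,\xi$.
\end{Lem}

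\begin{proof}
The first equality holds because $\bar p_1\xi$ is fixed by $N_0$. For the second we may take $\xi\in\sigma^{U_0}$, and regard $\sigma$ as a subspace of $\Ind_{\It}^{\Kt}\sigma$.

Let $r(u,v)\in\Tt_0$ be the middle factor in \eqref{E:swap}. For $j=0,1$ put $\nu_j=\int_{\p^j}\int_{\p}r(u,v)\,dv\,du$. By \eqref{E:torus}, $\nu_j$ commutes with $\Tt_0$. So it acts on $\tau$-isotypic vectors by a scalar $d_j$. By \eqref{E:swap},
\begin{equation}\label{E:nu}
\bar p_1p_j\bar p_1p_j=\nu_j\,\bar p_1p_j .
\end{equation}
Now $p_0\bar p_1\xi\in\sigma^{U_0}$, and $\bar p_1$ is injective on $\sigma^{U_0}$ because $\bar P_1$ is. Hence $p_0\bar p_1\xi=d_0\xi$. We must show that $d_0=|m|$.

If $u$ is a unit, then $z=1+uv$ is uniformly distributed in $1+\p$. So Lemma \ref{L:average}(1) gives
\[
d_0=q^{-1}d_1+(1-q^{-1})|m| .
\]
It remains to show that $d_1=|m|$.

Put $L=\bar p_1\sigma^{U_0}\neq0$ and $D=\bar p_1x(1)\bar p_1$. By \eqref{E:swap}, both $D$ and $D^*=\bar p_1x(-1)\bar p_1$ preserve $L$. Moreover $D$ acts on $L$ as
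\[
w_\alpha(1)\int_{1+\p}w_\alpha(b)^{-1}\,db .
\]
By Lemma \ref{L:average}(1), $D^*D=|m|$ on $L$.

The element $w_\alpha(-1)=\bar x(1)x(-1)\bar x(1)$ conjugates $\bar p_1$ to $p_1$. Therefore
\[
\bar p_1p_1\bar p_1=\bar x(1)\,D^*D\,\bar x(-1).
\]
Take $0\ne\eta\in L$. Then $\eta'=\bar x(1)\eta$ is an eigenvector of $\bar p_1p_1\bar p_1$ with eigenvalue $|m|\ne0$. By \eqref{E:nu}, $\nu_1\eta'=|m|\eta'$.

On the other hand, $\nu_1$ is supported on elements $t$ with $\alpha(t)\in1+\p$. Since $L$ is fixed by $\bar x(\p)$, such $t$ satisfy $t\bar x(1)\eta=\bar x(1)t\eta$. So $\nu_1\eta'=d_1\eta'$, and $d_1=|m|$.
\end{proof}

\subsection{Quadratic and braid relations}
Let $\Hcal_q$ be the Hecke algebra of $W$. It has generators $T_\alpha$ and quadratic relations $(T_\alpha-q)(T_\alpha+1)=0$.

\begin{Prop}\label{P:Hecke}
The operators $T_\alpha=q\,|n_\alpha|^{-1}P\Gcal_\alpha P$ preserve $V^\circ$ and make it an $\Hcal_q$-module. The action commutes with $\Tt_0$.
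\end{Prop}

\begin{proof}
We compute on $PV^\tau$. There $S:=P\Gcal_\alpha P$ equals $p_0\Gcal_\alpha p_0$. Since $\Gcal_\alpha p_0=\bar p_0\Gcal_\alpha$, Lemma \ref{L:G} gives $S^2=|m|\,p_0\bar p_0p_0$. By \eqref{E:bruhat},
\[
p_0\bar p_0p_0=q^{-1}p_0\bar p_1p_0+(1-q^{-1})S .
\]
Hence
\begin{equation}\label{E:quadratic}
S^2=|m|(1-q^{-1})S+|m|\,q^{-1}p_0\bar p_1p_0 .
\end{equation}
In particular $S$ commutes with $p_0\bar p_1p_0$.

It also commutes with $e_{N_0}e_{N_1^-}e_{N_0}$, and
\[
P\bar P_1P=e_{N_0}e_{N_1^-}e_{N_0}\cdot p_0\bar p_1p_0 .
\]
By \eqref{E:Vcirc}, $S$ preserves $V^\circ$. There Lemma \ref{L:constant} turns \eqref{E:quadratic} into the quadratic relation for $T_\alpha$.

Next let $\dot s_\alpha,\dot w\in\Kt$ normalize $\Tt$ and represent $s_\alpha$ and $w$. If $w^{-1}\alpha>0$, then
\[
P\dot s_\alpha P\dot wP=P\dot s_\alpha p_0\dot wP=P\dot s_\alpha\dot wP .
\]
So for a reduced word $s_{\alpha_1}\cdots s_{\alpha_k}$,
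\begin{equation}\label{E:word}
(P\Gcal_{\alpha_1}P)\cdots(P\Gcal_{\alpha_k}P)=P\Gcal_{\alpha_1}\cdots\Gcal_{\alpha_k}P .
\end{equation}
The braid relations now follow from Lemma \ref{L:G}. In a braid relation of odd length the two roots have the same $n_\alpha$, so the normalizing scalars agree.
\end{proof}

\subsection{Extending $\sigma$ to $\Kt$}

\begin{Thm}\label{T:extension}
The representation $\sigma$ has an extension to $\Kt$ such that, for all $\alpha\in\Delta$ and $\xi\in\sigma^{U_0}$,
\begin{equation}\label{E:key}
\Gcal_\alpha\xi=\bar p_1\xi=\bar p_0\xi,\qquad P\Gcal_\alpha\xi=|n_\alpha|\,\xi .
\end{equation}
Moreover $\sigma^{U_1}=\sigma^{U_0}$.
\end{Thm}

\begin{proof}
Let $V=\Ind_{\It}^{\Kt}\sigma$. It is the direct sum of the subspaces $V_w$ spanned by $\It\dot w\sigma$, for $w\in W$. If $\xi\in\sigma^{U_0}$, then $T_w\xi\in V_w$ by \eqref{E:word}. So the $\Tt_0$-map $\xi\mapsto\sum_wT_w\xi$ is injective on $\sigma^{U_0}$.

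Let $L\subseteq V^\circ$ be its image. Then $L\cong\tau$, and each $T_\alpha$ acts on $L$ by $q$. The $\It$-span $V_0$ of $L$ is a copy of $\sigma$, and $V_0^{U_0}=L$.

Let $\xi\in L$ be a unit vector. Then $P\Gcal_\alpha\xi=|m|\xi$. The vector $\Gcal_\alpha\xi$ is fixed by $\bar x(\Ocal)$, so
\[
\la\Gcal_\alpha\xi,\bar p_1\xi\ra=\la\Gcal_\alpha\xi,\xi\ra=|m| .
\]
Also $\|\Gcal_\alpha\xi\|^2=|m|$ by Lemma \ref{L:G}, and $\|\bar p_1\xi\|^2=|m|$ by Lemma \ref{L:constant}. Thus $\|\Gcal_\alpha\xi-\bar p_1\xi\|^2=0$. Applying $\bar p_0$ completes the proof of \eqref{E:key} on $L$.

The operator $w_\alpha(1)^{-1}\Gcal_\alpha$ is an average of elements of $\Tt_0$. It is injective on $L$, so it maps $L$ onto $L$. Hence
\begin{equation}\label{E:wL}
w_\alpha(1)L=\Gcal_\alpha L=\bar p_1L\subseteq V_0 .
\end{equation}
Now $V_0$ is spanned by $U_1^-L$, and so by $\Kt_1L$. Since $\Kt_1$ is normal in $\Kt$, it follows that $w_\alpha(1)$ preserves $V_0$. The group $\Kt$ is generated by $\It$ and the $w_\alpha(1)$. So $V_0$ is the required extension.

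Finally, $U_1$ and $U_1^-$ are conjugate in $\Kt$. So $\dim\sigma^{U_1}=\dim\tau=\dim\sigma^{U_0}$.
\end{proof}

From now on $\sigma$ denotes this extension. Suppose $|n|=1$ and $\omega$ is unramified. Then we may take for $\tau$ the line fixed by the split copy of $T(\Ocal)$, and $a_\alpha=1$. In that case $\sigma$ is trivial on the split copy of $K$.

\subsection{Archimedean fields}\label{SS:arch}
Let $K$ be the standard maximal compact subgroup, and put $a_\alpha=1$. If $F=\C$, the cover splits and $\pi$ is trivial on $T$. We let $\sigma$ be the genuine character of $\Kt$ that is trivial on $K$. We do the same if $F=\R$ and $n=1$.

Let $F=\R$ and $n=2$. Then $\pi$ is trivial on the identity component of $\Tt$, and is irreducible on $\Tt\cap\Kt$. By $W$-invariance, $h_\beta(-1)$ acts trivially for every root $\beta$ with $n_\beta=1$. So $\pi|_{\Tt\cap\Kt}$ is pseudospherical in the sense of \cite{ABPTV}.

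Let $Z_\alpha=X_\alpha-X_{-\alpha}$ in the Lie algebra of $K$. By \cite[\S\S4--5]{ABPTV}, $\pi|_{\Tt\cap\Kt}$ extends to a representation $\sigma$ of $\Kt$ such that $Z_\alpha$ has eigenvalues $\pm i/2$ if $n_\alpha=2$, and acts by $0$ if $n_\alpha=1$.

\section{Intertwining operators}\label{S:GK}

\subsection{Multiplicity spaces}
For $\lambda\in X\otimes\C$, let $I(\lambda)$ be the normalized principal series induced from $\pi\otimes|\lambda|$. Its vectors are functions $\Gt\to\pi$.

Let $F$ be non-archimedean. Each simple $\Hcal_q$-module $E$ is $\rho_E^{\,I}$ for a unique irreducible constituent $\rho_E$ of $\Ind_I^K\one$. Here $T_\alpha$ acts as $qPw_\alpha(1)P$. We have $\rho_E^{U_0}=E$, and the index character $\one$ gives the trivial representation.

Since $K_1$ acts trivially on $\rho_E$ and $\sigma^{U_1}=\sigma^{U_0}$,
\begin{equation}\label{E:tensor}
P(\xi\otimes\eta)=P\xi\otimes P\eta\qquad(\xi\in\sigma,\ \eta\in\rho_E).
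\end{equation}
Fix an isometric $\Tt_0$-embedding $j:\sigma^{U_0}\to\pi$. By the Iwasawa decomposition, \eqref{E:tensor} and Lemma \ref{L:multfree}, there is an isomorphism
\begin{equation}\label{E:mult}
E^*\xrightarrow{\ \sim\ }\Hom_{\Kt}(\sigma\otimes\rho_E,I(\lambda)),\qquad \ell\mapsto f_{\ell,\lambda}.
\end{equation}
It is given by
\[
f_{\ell,\lambda}(\xi)(k)=(j\otimes\ell)(Pk\xi)\qquad(\xi\in\sigma\otimes\rho_E,\ k\in\Kt).
\]
Give the target the Hilbert--Schmidt inner product coming from $L^2(K)$. Then \eqref{E:mult} multiplies inner products by $\dim\tau$.

If $F$ is archimedean we allow only $E=\one$, with $\rho_E$ trivial. Then \eqref{E:mult} holds with $P=1$ and $j$ the identity of $\pi$.

\subsection{The Gindikin--Karpelevich formula}
Let $\alpha\in\Delta$, $m=n_\alpha$ and $w=w_\alpha(1)$. Let $\iota$ be a unitary operator on $\pi$ with
\begin{equation}\label{E:iota}
\iota\,\pi(t)=\pi(wtw^{-1})\,\iota\qquad(t\in\Tt).
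\end{equation}
It exists by \eqref{E:invariant}, and it is unique up to a scalar of modulus one. Put $s=\la\lambda,m\alphac\ra$. For $\re s>0$ define $M_\alpha(\lambda):I(\lambda)\to I(s_\alpha\lambda)$ by
\[
M_\alpha(\lambda)f(g)=\iota\int_Ff(w^{-1}x_\alpha(u)g)\,du .
\]
The measure gives $\Ocal$ volume one. On $\R$ it is Lebesgue measure, and on $\C$ it is twice Lebesgue measure.

Let $\zeta(s)$ be $(1-q^{-s})^{-1}$, $\pi^{-s/2}\Gamma(s/2)$ or $(2\pi)^{1-s}\Gamma(s)$ in these three cases. In the non-archimedean case put
\[
N_\alpha(s)=\frac{q^{-1}(1-q^{-s})\,T_\alpha+(1-q^{-1})\,q^{-s}}{1-q^{-1-s}}\in\Hcal_q .
\]
It acts by $1$ on $E=\one$. In the archimedean case put $N_\alpha(s)=1$.

\begin{Thm}\label{T:GK}
There is a choice of $\iota$, independent of $E$ and $\lambda$, such that $M_\alpha(\lambda)\circ f_{\ell,\lambda}=f_{\ell',s_\alpha\lambda}$ with
\[
\ell'=|m|^{1/2}\,\frac{\zeta(s)}{\zeta(s+1)}\;\ell\circ N_\alpha(s).
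\]
\end{Thm}

\begin{proof}
Suppose first that $F$ is non-archimedean.

\emph{The choice of $\iota$.} Let $\xi\in\sigma^{U_0}$. By \eqref{E:wL}, $w\xi=\Gcal_\alpha\xi'$ for some $\xi'\in\sigma^{U_0}$. Then $\|\xi\|^2=|m|\,\|\xi'\|^2$, and $Pw\xi=|m|\xi'$ by \eqref{E:key}. So $\gamma=|m|^{-1/2}Pw$ is a unitary operator on $\sigma^{U_0}$. It satisfies the analogue of \eqref{E:iota} for $t\in\Tt_0$. By Lemma \ref{L:multfree} we can choose $\iota$ so that $\iota j=j\gamma$.

\emph{The integral.} Let $\xi\in\sigma^{U_0}$, $\eta\in E$ and $f=f_{\ell,\lambda}(\xi\otimes\eta)$. Then $f$ is right invariant under $U_0$, and
\[
M_\alpha(\lambda)f(w)=\iota\int_Ff(\bar x(v))\,dv .
\]
By \eqref{E:key},
\[
\bar p_0(\xi\otimes\eta)=\bar p_0(\bar p_1\xi\otimes\eta)=\Gcal_\alpha\xi\otimes\bar p_0\eta .
\]
By \eqref{E:bruhat}, $P\bar p_0\eta=q^{-1}\eta+(1-q^{-1})q^{-1}T_\alpha\eta=q^{-2}T_\alpha^2\eta$. So the integral over $\Ocal$ is
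\[
|m|\,j(\xi)\,\ell(q^{-2}T_\alpha^2\eta).
\]

Now let $-v^{-1}=\varpi^kb$ with $k\ge1$ and $b\in\Ocal^\times$. By \eqref{E:bruhat} and \eqref{E:cocycle},
\[
f(\bar x(v))=q^{-k(1+s/m)}\,c_\alpha(\varpi^k,b)^{-1}\,\pi(h_\alpha(\varpi^k))\,j(Pw_\alpha(b)\xi)\,\ell(q^{-1}T_\alpha\eta).
\]
The set of these $v$ has volume $q^k(1-q^{-1})$. If $m\nmid k$, the integral over it vanishes by Lemma \ref{L:average}(2). If $m\mid k$, the symbol is trivial and $\pi(h_\alpha(\varpi^k))=1$. Then by \eqref{E:key} the integral is
\[
(1-q^{-1})\,q^{-ks/m}\,|m|\,j(\xi)\,\ell(q^{-1}T_\alpha\eta).
\]
Summing over $k$, we get
\[
M_\alpha(\lambda)f(w)=|m|\,j(\gamma\xi)\;\ell\Big(\Big(q^{-1}T_\alpha+\frac{(1-q^{-1})q^{-s}}{1-q^{-s}}\Big)q^{-1}T_\alpha\eta\Big).
\]
On the other hand, by \eqref{E:tensor},
\[
f_{\ell',s_\alpha\lambda}(\xi\otimes\eta)(w)=|m|^{1/2}\,j(\gamma\xi)\,\ell'(q^{-1}T_\alpha\eta).
\]
Since $T_\alpha$ is invertible, comparing the two expressions gives the formula.

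\emph{Archimedean fields.} Take $\iota=\sigma(w)$ and again evaluate at $w$. Put $z=s/m$. Over $\C$ the scalar is
\[
\int_\C(1+v\bar v)^{-1-z}\,dv=\frac{2\pi}{z}=m\,\frac{\zeta(s)}{\zeta(s+1)},
\]
and $m=|m|^{1/2}$ for the normalized absolute value.

Over $\R$, take an eigenvector of $Z_\alpha$ with eigenvalue $i\kappa$. The Iwasawa decomposition of $\bar x(v)$ gives the scalar
\[
\int_\R(1+v^2)^{-\frac{1+z}2}e^{\pm i\kappa\arctan v}\,dv=\frac{\pi\,2^{1-z}\,\Gamma(z)}{\Gamma(\frac{z+1+\kappa}2)\,\Gamma(\frac{z+1-\kappa}2)} .
\]
By the duplication formula, this is $\zeta(z)/\zeta(z+1)$ if $\kappa=0$, and $\sqrt2\,\zeta(2z)/\zeta(2z+1)$ if $\kappa=\pm\frac12$.
\end{proof}

\begin{Rmk}
For the linear group $G'$ and the trivial character, the same computation applies with $\sigma=\one$ and with $n_\alpha\alphac$ as the coroot. It gives the same formula without the factor $|m|^{1/2}$. This is Casselman's formula \cite[Theorem 3.4]{Ca}.
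\end{Rmk}

\subsection{Detecting subrepresentations}

\begin{Lem}\label{L:detect}
Let $F$ be non-archimedean, and let $V\ne0$ be a subrepresentation of $I(\lambda)$. Then $\Hom_{\Kt}(\sigma\otimes\rho_E,V)\neq0$ for some $E$.
\end{Lem}

\begin{proof}
Evaluation at $1$ maps $V$ onto $\pi$. So there is $f\in V^\tau$ with $f(1)\ne0$. After translating $f$ by a suitable element of $Z$, we may assume that $U_1^-$ fixes $f$. Then $(P\bar P_1f)(1)=f(1)\neq0$.

By Proposition \ref{P:Dat}, $V|_{\It}$ contains $\sigma$. So $V$ receives a nonzero map from $\Ind_{\It}^{\Kt}\sigma=\sigma\otimes\Ind_I^K\one$.
\end{proof}

\section{Global Shimura correspondence}\label{S:global}

Now $F$ is a number field with ring of adeles $\A$. We fix a pinning over $F$. The cover $\Gt(\A)$ splits over $G(F)$, and the splitting respects the elements $x_\alpha$, $w_\alpha$ and $h_\alpha$ \cite{Mat}. We write $Z$ for the center of $\Tt(\A)$, and $Z_v$ for its local factors.

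\subsection{Distinguished automorphic characters}
Let $m\mid n$. We use two standard facts. The annihilator of $F^\times$ under the global $m$-th Hilbert symbol is $F^\times\A^{\times m}$. An element of $F^\times$ that is an $m$-th power at almost all places is an $m$-th power, since $\mu_m\subseteq F$.

By the first fact and \eqref{E:smith}, $T(F)Z$ is a maximal abelian subgroup of $\Tt(\A)$. It is closed and cocompact. We call a genuine unitary character $\omega$ of $T(F)Z$ \emph{distinguished automorphic} if it is trivial on $T(F)$ and every $\omega_v$ is distinguished.

\begin{Prop}\label{P:omega}
Distinguished automorphic characters exist. The component at one place can be any given distinguished character.
\end{Prop}

\begin{proof}
Let $C\subseteq Z$ be the group of products $\prod_{\alpha\in\Delta}h_\alpha(b_\alpha)$ with $b_\alpha\in\A^{\times n_\alpha}$. If such a product lies over $T(F)$, then every $b_\alpha$ is rational, so the product lies in the split copy of $T(F)$. Hence $T(F)C\cap\mu_n=1$. The group $T(F)C$ is closed, because the power maps of $\A^\times/F^\times$ are proper.

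Let $v$ be a place, and let $C_v$ be the local analogue of $C$. It has finite index in $Z_v$. By the second fact above, $Z_v\cap\mu_nT(F)C=\mu_nC_v$. So a distinguished $\omega_v$ extends to a character of the closed group $Z_vT(F)C$ that is trivial on $T(F)C$. By Pontryagin duality it extends further to $T(F)Z$. Local distinguished characters exist because $C_v\cap\mu_n=1$.
\end{proof}

Fix $\omega$, and let $\pi\subseteq L^2(T(F)\backslash\Tt(\A))$ be the representation induced from it. By the Stone--von Neumann theorem, $\pi$ is irreducible and isomorphic to $\bigotimes_v\pi_v$; compare \cite[\S II.1]{KP} and \cite{We1}.

At each place we choose $\tau_v$, $a_{\alpha,v}$, $K_v$ and $\sigma_v$ as in \S\S\ref{S:torus}--\ref{S:K}, making the unramified choices almost everywhere. Put $K=\prod K_v$ and $\sigma=\bigotimes\sigma_v$. The elements $a_\alpha=(a_{\alpha,v})$ are ideles. Define $H_0\in Y\otimes\R$ by
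\[
\la\alpha,H_0\ra=\log|a_\alpha|_\A\qquad(\alpha\in\Delta).
\]

Let $E=\bigotimes_vE_v$, where $E_v=\one$ for almost all $v$ and for all archimedean $v$. Put $\rho_E=\bigotimes_v\rho_{E_v}$. Since $G'$ has the same finite Hecke algebras as $G$, we get in the same way a representation $\rho'_E$ of $K'$.

Let $I(\lambda)=\bigotimes I_v(\lambda)$. By \eqref{E:mult} we have an isomorphism
\[
E^*\xrightarrow{\ \sim\ }\Hom_{\Kt}(\sigma\otimes\rho_E,I(\lambda)),\qquad
\ell\mapsto\mathbf f_{\ell,\lambda}:=e^{\la\lambda,H_0\ra}f_{\ell,\lambda}.
\]
Let $\mathbf f'_{\ell,\lambda}$ be the analogous sections for $G'$, without the exponential factor.

\subsection{Pseudo-Eisenstein series}
Let $\phi:X\otimes\C\to E^*$ be a Paley--Wiener function, and let $\lambda_0$ be sufficiently dominant. For $\xi\in\sigma\otimes\rho_E$ put
\[
\theta_\phi(\xi)(g)=\sum_{\gamma\in B(F)\backslash G(F)}\ \int_{\re\lambda=\lambda_0}\mathbf f_{\phi(\lambda),\lambda}(\xi)(\gamma g)(1)\,d\lambda .
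\]
The final evaluation at $1$ uses the realization of $\pi$ by functions on $\Tt(\A)$.

By definition, $L^2_\omega$ is the closed span of all pseudo-Eisenstein series attached to $\pi$ and its twists by $|\lambda|$, for all $K$-types. So the $\theta_\phi$ are dense in the Hilbert space
\[
\Lcal(E)=\Hom_{\Kt}(\sigma\otimes\rho_E,L^2_\omega).
\]
In the same way we define elements $\theta'_\phi$, which are dense in $\Lcal'(E)=\Hom_{K'}(\rho'_E,L^2_1(G'))$.

Let $M(w,\lambda):I(\lambda)\to I(w\lambda)$ be the global intertwining operator. It maps to $I(w\lambda)$ because $\omega$ is $W$-invariant. Through the sections $\mathbf f$, we view it as an endomorphism of $E^*$.

The scalar product formula \cite[II.2.1]{MW}, which is proved there for covering groups, states that up to a positive constant
\begin{equation}\label{E:scalar}
\la\theta_\phi,\theta_{\phi'}\ra=\int_{\re\lambda=\lambda_0}\ \sum_{w\in W}\big\la M(w,\lambda)\phi(\lambda),\,\phi'(-w\bar\lambda)\big\ra\,d\lambda .
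\end{equation}
The factor $e^{\la\lambda,H_0\ra}$ does not affect the inner product here, since it cancels in the pairing of $I(\lambda)$ with $I(-\bar\lambda)$. The same formula holds for $G'$, with operators $M'(w,\lambda)$ on $E^*$.

\subsection{Global intertwining operators}
Let $\Lambda_F(s)=|D_F|^{s/2}\prod_v\zeta_v(s)$ be the completed zeta function, and put $c(s)=\Lambda_F(s)/\Lambda_F(s+1)$.

\begin{Prop}\label{P:match}
For all $w\in W$ and all sufficiently dominant $\lambda$, we have $M(w,\lambda)=M'(w,\lambda)$ on $E^*$.
\end{Prop}

\begin{proof}
Both sides factor along a reduced word. So it suffices to treat a simple reflection $s_\alpha$ when $s=\la\lambda,n_\alpha\alphac\ra$ has large real part.

\emph{Step 1: equality up to a constant.} Let $w_\alpha=w_\alpha(1)\in G(F)$. Then
\[
M(s_\alpha,\lambda)f(g)=\iota_\A\int_\A f(w_\alpha^{-1}x_\alpha(u)g)\,du,\qquad(\iota_\A\varphi)(t)=\varphi(w_\alpha^{-1}tw_\alpha).
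\]
The operator $\iota_\A$ is unitary and satisfies \eqref{E:iota}. The measure $du$ gives $\A/F$ volume one, so it is $|D_F|^{-1/2}$ times the product of our local measures.

Theorem \ref{T:GK} refers to the rescaled local pinning. Its Weyl element is $h_\alpha(a_{\alpha,v})w_\alpha$, and its root element is $x_\alpha(a_{\alpha,v}u)$. A change of variables shows that the local operator of Theorem \ref{T:GK} is
\[
f\mapsto|a_{\alpha,v}|^{\la\lambda,\alphac\ra}\;\iota_v\int_{F_v}f(w_\alpha^{-1}x_\alpha(u)\,\cdot\,)\,du .
\]
Here $\iota_v$ is unitary, satisfies \eqref{E:iota} for $w_\alpha$, and is independent of $\lambda$ and $E$. For almost all $v$ it fixes the unramified vector.

By Schur's lemma, $\iota_\A=C_\alpha\bigotimes\iota_v$ with $|C_\alpha|=1$. The factor $|a_\alpha|_\A^{-\la\lambda,\alphac\ra}=e^{\la s_\alpha\lambda-\lambda,H_0\ra}$ is absorbed by the definition of $\mathbf f$. Also $\prod_v|n_\alpha|_v=1$. So Theorem \ref{T:GK} gives
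\[
M(s_\alpha,\lambda)\,\ell=C_\alpha\,c(s)\;\ell\circ\bigotimes_vN_{\alpha,v}(s).
\]
By the remark after that theorem, $M'(s_\alpha,\lambda)$ is given by the same formula with $C_\alpha$ replaced by $1$.

\emph{Step 2: the constant is $1$.} Since $C_\alpha$ does not depend on $E$, we may take $E=\one$. Then $M(s_\alpha,\lambda)=C_\alpha c(s)$.

Restrict the sections $\mathbf f_{\ell,\lambda}(\xi)$ to the Levi subgroup of semisimple rank one attached to $\alpha$, with the usual modulus twist. The integral defining $M(s_\alpha,\lambda)$ takes place in this subgroup. Apply the scalar product formula there, to the product of a Paley--Wiener function $\phi(s)$ and a fixed function of the central variables. Since norms are non-negative,
\[
\frac1{2\pi i}\int_{\re s=2}\Big(\phi(s)\overline{\phi(-\bar s)}+C_\alpha\,c(s)\,\phi(s)\overline{\phi(\bar s)}\Big)\,ds\ \ge\ 0 .
\]
Choose $\phi$ with $\phi(1)=1$, and replace it by $e^{k(s-1)}\phi(s)$ with $k>0$. The first term contributes $O(e^{-2k})$.

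On the strip $\frac12\le\re s\le2$, the function $c(s)$ has a single pole, at $s=1$, and its residue $r$ is positive. Away from the pole it has polynomial growth. Moving the contour to $\re s=\frac12$ shows that the second term contributes $C_\alpha r+O(e^{-k})$.

Letting $k\to\infty$ gives $C_\alpha r\ge0$. Hence $C_\alpha=1$.
\end{proof}

\subsection{The correspondence}
A \emph{multiplier} is a $W$-invariant function $\psi$ on $X\otimes\C$ that is the Fourier transform of a compactly supported distribution. It acts by $\theta_\phi\mapsto\theta_{\psi\phi}$ and $\theta'_\phi\mapsto\theta'_{\psi\phi}$. These maps are well defined by \eqref{E:scalar}. On both groups, the unramified Hecke operators and the center of the enveloping algebra act by multipliers.

\begin{Thm}\label{T:global}
For every $E$, a positive multiple of the map $\theta_\phi\mapsto\theta'_\phi$ extends to a unitary isomorphism $\Lcal(E)\to\Lcal'(E)$. It commutes with all multipliers.
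\end{Thm}

\begin{proof}
Take $\lambda_0$ sufficiently dominant for both groups. By \eqref{E:scalar} and Proposition \ref{P:match}, the forms $\la\theta_\phi,\theta_{\phi'}\ra$ and $\la\theta'_\phi,\theta'_{\phi'}\ra$ agree up to a positive constant. Both families are dense. Compatibility with multipliers is clear from the definition.
\end{proof}

\begin{Prop}\label{P:exhaust}
Let $\Pi\subseteq L^2_\omega$ be an irreducible subrepresentation that contains $\sigma_v$ at each archimedean place. Then $\Hom_{\Kt}(\sigma\otimes\rho_E,\Pi)\ne0$ for some $E$.
\end{Prop}

\begin{proof}
The space $\Pi$ is not orthogonal to all pseudo-Eisenstein series attached to $\pi$. So the constant terms along $B$ of its automorphic forms have a nonzero component in some twist of $\pi$. Taking a leading coefficient of this component embeds the $K$-finite vectors of $\Pi$ in some $I(\lambda)$.

Thus $\Pi_v\subseteq I_v(\lambda)$ for all finite $v$. At almost all places $\Pi_v$ is unramified, and we take $E_v=\one$. At the other finite places we apply Lemma \ref{L:detect}.
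\end{proof}

\section{The residual spectrum and unitarity}\label{S:discrete}

From now on $E=\one$. Let $\mathscr A\subseteq(X\otimes\C)/W$ be the set of classes of the semisimple elements $\frac12h+\nu$. Here $(e,h,f)$ is an $\mathfrak{sl}_2$-triple in $\mathfrak g^\vee$, possibly zero, and $\nu$ lies in the Lie algebra of a maximal compact subgroup of its centralizer.

We quote the theorem for linear groups.

\begin{Thm}[\cite{DHO1,DHO2}, \cite{KO}]\label{T:linear}
Let $G'$ be a split semisimple group over a number field. There are a measure $\mu$ on $(X\otimes\C)/W$ and a unitary isomorphism $\Lcal'(\one)\cong L^2(\mu)$ under which multipliers act by multiplication. The support of $\mu$ is $\mathscr A$. Its atoms are the points $\lambda_e$ with $e$ distinguished.
\end{Thm}

By Theorem \ref{T:global}, the same description holds for the cover:
\begin{equation}\label{E:spectrum}
\Hom_{\Kt}(\sigma,L^2_\omega)\cong L^2(\mu).
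\end{equation}
This determines the continuous pseudo-spherical spectrum as well as the discrete one. We now translate it into statements about representations.

Let $e_\sigma$ be the idempotent of $\sigma$. For $h\in C_c^\infty(\Gt(\A))$, let $h^\natural$ be the average of $e_\sigma*h*e_\sigma$ under conjugation by $\Kt$. These functions form an algebra $\Hcal_\sigma$.

The function $h^\natural$ acts on the line $\Hom_{\Kt}(\sigma,I(\lambda))$ by a scalar $\hat h(\lambda)$. By Theorem \ref{T:GK}, the intertwining operators are generically nonzero on this line. So $\hat h$ is $W$-invariant, and it is a multiplier. Thus $h^\natural$ acts on \eqref{E:spectrum} as multiplication by $\hat h$. The same holds for a function $h$ at a single place.

An irreducible representation containing $\sigma$ is determined by the action of $\Hcal_\sigma$ on its multiplicity space. The character $h^\natural\mapsto\hat h(\lambda)$ corresponds to $J(\lambda)=\bigotimes J_v(\lambda)$. The infinitesimal character of $J(\lambda)$ at an archimedean place determines $W\lambda$. So the functions $\hat h$ separate the points of $(X\otimes\C)/W$.

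\subsection{The discrete spectrum}

\begin{Thm}\label{T:discrete}
For every distinguished nilpotent orbit $e$ of $\mathfrak g^\vee$, the representation $J(\lambda_e)$ occurs in $L^2_\omega$ with multiplicity one. These representations are pairwise non-isomorphic. They are the only irreducible subrepresentations of $L^2_\omega$ that contain $\sigma$.
\end{Thm}

\begin{proof}
By \eqref{E:spectrum} and the separation property, the joint eigenspaces of $\Hcal_\sigma$ in $\Lcal(\one)$ correspond to the atoms of $\mu$. Each has dimension one.

Let $\theta$ span the eigenspace at $\lambda_e$, and let $\Pi$ be the closed invariant subspace generated by its image. Since $\Hcal_\sigma\theta=\C\theta$, the $K$-type $\sigma$ occurs once in $\Pi$. It also generates $\Pi$. So $\Pi$ is irreducible, and $\Pi\cong J(\lambda_e)$.

Conversely, let $\Pi\subseteq L^2_\omega$ be irreducible and contain $\sigma$. Then $\Hom_{\Kt}(\sigma,\Pi)$ is a topologically irreducible module for $\Hcal_\sigma$, which acts through commuting normal operators. So it is one of the eigenlines. This gives both exhaustion and multiplicity one.

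Finally, distinct nilpotent orbits have distinct elements $\lambda_e$.
\end{proof}

\subsection{Local unitarity}

\begin{Thm}\label{T:unitary}
Let $k$ be a local field of characteristic zero containing the $n$-th roots of unity, and let $\omega_k$ be a distinguished character. Then the representation $J(\lambda)$ of $\Gt(k)$ is unitarizable for every $\lambda\in\mathscr A$. In particular this holds for $\lambda=\lambda_e$, for every nilpotent $e\in\mathfrak g^\vee$.
\end{Thm}

\begin{proof}
Choose a number field $F\subseteq k$ that is dense in $k$ and contains $\mu_n$, so that $k=F_v$. By Proposition \ref{P:omega} there is a distinguished automorphic character $\omega$ with $\omega_v=\omega_k$.

Let $h=h_1^**h_1$ with $h_1\in C_c^\infty(\Gt(k))$. Then $h^\natural$ is a positive operator in every unitary representation. By \eqref{E:spectrum}, $\hat h\ge0$ almost everywhere for $\mu$. By continuity, $\hat h\ge0$ on $\mathscr A$.

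Now $\dim\sigma_v\cdot\hat h(\lambda)$ is the integral of $h$ against the function
\[
g\mapsto\operatorname{Tr}\big(e_{\sigma_v}\,J(\lambda)(g)\,e_{\sigma_v}\big).
\]
So for $\lambda\in\mathscr A$ this function is of positive type. The unitary representation that it defines is a finite multiple of $J(\lambda)$.
\end{proof}

\end{document}
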